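\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}
\def\wt{\widetilde}
\def\<{\langle}
\def\>{\rangle}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\newcommand\bL{\mathbb{L}}
\newcommand\bM{\mathbb{M}}
\newcommand\bR{\mathbb{R}}
\newcommand\bH{\mathbb{H}}
\newcommand\bX{\mathbb{X}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
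\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\sH{\mathsf{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf A sharp $L^p$-theory of SPDEs with measurable coefficients
driven by L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact range of exponents $p\geq 2$ for which second order SPDEs with
gradient noise and merely measurable coefficients are solvable in $W^{1,p}$. Under the
usual condition $\delta I\leq a-\frac12\sigma\sigma^*\leq a\leq KI$ the range is
$p<1+\sqrt{K/(K-\delta)}$, in every dimension. More generally, we give a necessary and
sufficient condition for every rotation invariant class of coefficients. At the critical
exponent a weak type estimate holds, but a solution with smooth data can almost surely
fail to have its gradient in $L^p$. The equations are driven by L\'evy processes. In the
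results above the gradient multiplies the Wiener components. When it also multiplies the
jumps, we prove solvability for the same exponents in a mixed norm. We also show that the
best constant in Krylov's $L^p$-estimate for the stochastic heat equation is $(p-1)/\sqrt2$.
\end{abstract}

\section{Introduction}

Fix $T>0$ and a probability space $(\Omega,\cF,P)$ with a complete right continuous
filtration $\{\cF_t\}$, whose predictable $\sigma$-field is denoted by $\cP$. The noise
consists of independent real L\'evy processes $Z^1,Z^2,\dots$ with respect to this
filtration, normalized by $\E Z^k_1=0$ and $\E|Z^k_1|^2=1$. Some of them may be Wiener
processes. We study the equation
\begin{equation}\label{e:main}
du=\big(D_i(a^{ij}u_{x^j}+\bar b^iu+f^i)+b^iu_{x^i}+cu+f^0\big)\,dt
+\big(\sigma^{ik}u_{x^i}+\mu^ku+g^k\big)\,dZ^k_t
\end{equation}
on $(0,T)\times\bR^d$, with $u(0)=u_0$. Repeated indices are summed over
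$1\leq i,j\leq d$ and $k\geq1$. The coefficients are random, and $a=(a^{ij})$ and
$\sigma=(\sigma^{ik})$ are only measurable in $(t,x)$. When $a$ is Lipschitz in $x$,
\eqref{e:main} includes the non-divergence form equation with leading term
$a^{ij}u_{x^ix^j}$. The customary structural hypothesis is
\begin{equation}\label{e:usual}
a=a^*,\qquad \delta I\leq a-\alpha\leq a\leq KI,
\qquad\hbox{where }\ \alpha:=\tfrac12\sigma\sigma^* .
\end{equation}

For $p=2$ this hypothesis is enough for unique solvability in $W^{1,p}$; see \cite{CK1}.
For $p>2$ and Wiener noise there is the theory of Krylov \cite{Kr99,Kr09}. It proceeds by
freezing the coefficients, and so it needs their oscillation on small balls to be small.
Chen and Kim \cite{CK2} carried this approach over to L\'evy noise, with $a$ uniformly
continuous and, when $p>2$, with $\sigma=0$. Related estimates for jump noise are in
\cite{KK,MP}. Continuity is a serious restriction, since coefficients that come from a
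quasilinear equation or from a feedback control are a priori only measurable. For
measurable coefficients and Wiener noise, Bechtel and Veraar \cite{BeV} proved that
$Du\in L^p(\Omega\times(0,T);L^2)$ for $p$ in an unspecified interval $[2,p_0]$. To our
knowledge, the set of $p$ for which there is a $W^{1,p}$-theory was unknown even for
$$
du=u_{xx}\,dt+\sigma(t,x)u_x\,dW_t,\qquad x\in\bR,\quad |\sigma|\leq1 .
$$

We determine this set. For the last equation it is $2\leq p<1+\sqrt2$. In general the
right hypothesis is that, for some constant $\theta>0$ and uniformly in $(\omega,t,x)$
and $|\xi|=1$,
\begin{equation}\label{e:ppar}
4\theta\,(a-\alpha)\xi\cdot\xi>\frac{p(p-2)}{(p-1)^2}\,|a\xi+\theta\xi|^2 .
\end{equation}
For $p=2$ this is stochastic parabolicity. We prove that \eqref{e:ppar} is sufficient,
and that it is necessary for every class of coefficients that is invariant under
rotations. For the class \eqref{e:usual} it becomes $p<1+\sqrt{K/(K-\delta)}$. A
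parabolicity condition depending on $p$ was found by Brze\'zniak and Veraar \cite{BrV}
for a nonlocal noise operator, where it reflects the growth of moments in $\omega$.
The obstruction here is of a different kind, and it is present on almost every path.

The corresponding question without noise goes back to Meyers \cite{Me}. For elliptic
equations in the plane the critical exponent comes from Astala's theorem \cite{As}; see
\cite{AFS,F}. For parabolic equations on the line with $\delta\leq a\leq K$, Dong and Li
\cite{DL} showed that the estimate fails at $p=2/(1-\sqrt{\delta/K})$ and holds in a
smaller interval whose length has the correct order. Such questions are tied to the
$L^p$-norm of the Beurling--Ahlfors transform, which was recently determined in
\cite{A}, following the real-valued case in \cite{G}. Our contribution concerns the
noise, which changes the answer even in order of magnitude. As $\delta/K\to0$, the
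admissible interval for \eqref{e:usual} has length of order $\delta/K$ instead of
$\sqrt{\delta/K}$.

The key estimate is a stochastic counterpart of the main inequality of \cite{A}, and we
claim no novelty for its deterministic mechanism. That mechanism combines the obstacle
decomposition of Ouyang, Spector and Stockdale \cite{OSS} with a function of Burkholder
and \v Sver\'ak; see \cite{BM,Bu}. The reduction of an equation with measurable
coefficients to such an estimate is modeled on the Beltrami equation, as in \cite{IS},
and our examples use the staircase laminates of \cite{F,AFS}. There are two new
ingredients. The first is an obstacle problem for a backward SPDE in an arbitrary
filtration. On its coincidence set the Wiener integrand vanishes, although the drift
need not. The second is that waves travelling along Wiener paths realize the null
directions of the quadratic form in It\^o's energy identity. This is why the sufficient
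condition is also necessary.

Section 2 contains the statements. The stochastic heat equation is treated in Section 3,
solvability is proved in Section 4, and the examples are constructed in Section 5.

The following notation is used throughout. We write $Du=(u_{x^1},\dots,u_{x^d})$,
$\sigma^*\xi=(\sigma^{ik}\xi^i)_{k\geq1}$, $r\wedge s=\min\{r,s\}$,
$r\vee s=\max\{r,s\}$ and $r_+=r\vee0$. The norm and inner product of the Hilbert space
in which a function takes its values are $|\cdot|$ and a dot, and $w/|w|:=0$ if $w=0$.
The Lebesgue measure of a set $A$ is $|A|$, and $(f,g)=\int_{\bR^d}fg\,dx$. The letter
$N$ stands for constants that may change from line to line.

\section{Main results}

Let $\nu_k$ be the L\'evy measure of $Z^k$ and put $\cW=\{k:\nu_k=0\}$. Thus $Z^k$ is a
standard Wiener process exactly when $k\in\cW$. For a sequence $g=(g^k)$ we write
$\wt g=(g^k1_{k\notin\cW})$.

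A function of $(\omega,t,x)$ is called predictable if it is
$\cP\otimes\cB(\bR^d)$-measurable. For $2\leq p<\infty$, let $\bL_p$ and $\bM_p$ be the
spaces of predictable functions, with scalar, vector or $\ell^2$ values, for which
$$
\|u\|_{\bL_p}=\Big(\E\int_0^T\!\!\int_{\bR^d}|u|^p\,dxdt\Big)^{1/p},\qquad
\|u\|_{\bM_p}=\Big(\int_{\bR^d}\Big(\E\int_0^T|u|^2\,dt\Big)^{p/2}dx\Big)^{1/p}
$$
are finite. Then $\bL_p\subset\bM_p$ and $\bL_2=\bM_2$. We put
$H^\gamma_p=(1-\Delta)^{-\gamma/2}L^p(\bR^d)$ and
$\bH^\gamma_p=(1-\Delta)^{-\gamma/2}\bL_p$. If $\bX$ is $\bL_p$ or $\bM_p$, then $\bX^1$
is the space of $u$ with $\|u\|_{\bX^1}:=\|u\|_{\bX}+\|Du\|_{\bX}<\infty$. In particular
$\bL_p^1=\bH^1_p$.

\begin{defn}\rm
A function $u\in\bX^1$ is a solution of \eqref{e:main} if, for each
$\phi\in C_c^\infty(\bR^d)$ and almost all $(\omega,t)$,
\begin{align*}
(u(t),\phi)=(u_0,\phi)&+\int_0^t\big[(b^iu_{x^i}+cu+f^0,\phi)
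-(a^{ij}u_{x^j}+\bar b^iu+f^i,\phi_{x^i})\big]\,ds\\
&+\int_0^t(\sigma^{ik}u_{x^i}+\mu^ku+g^k,\phi)\,dZ^k_s .
\end{align*}
\end{defn}

\begin{assumption}\label{a:1}
(i) The coefficients are predictable, $u_0$ is $\cF_0$-measurable, and
$|\bar b|+|b|+|c|+|\mu|\leq L$.

(ii) There are constants $\theta>0$ and $\kappa\in(0,1)$ such that, for all
$\omega,t,x$ and $\xi\in\bR^d$,
\begin{equation}\label{e:kappa}
4\theta\,(a-\alpha)\xi\cdot\xi\geq(1-\kappa^2)\,|a\xi+\theta\xi|^2 .
\end{equation}
\end{assumption}

The matrix $a$ need not be symmetric. Expanding the squares shows that \eqref{e:kappa}
is the same as
\begin{equation}\label{e:beltrami}
|a\xi-\theta\xi|^2+2\theta|\sigma^*\xi|^2\leq\kappa^2|a\xi+\theta\xi|^2 .
\end{equation}
It holds for some $\theta$ and $\kappa$ if and only if $a$ is bounded and $a-\alpha$ is
uniformly positive definite. The next assumption concerns the jumps only, and it is
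empty for equations driven by Wiener processes.

\begin{assumption}[$p$]\label{a:2}
For $k\notin\cW$ we have $\sigma^{ik}=0$ and $\int|z|^p\,\nu_k(dz)\leq L$. Also
$|\wt\mu(t,x)-\wt\mu(t,y)|\leq L|x-y|$.
\end{assumption}

The size of the data is measured by
$$
\cD_p:=\sum_{i=0}^d\|f^i\|_{\bL_p}+\|g\|_{\bL_p}+\|\wt g\|_{\bH^{1-2/p}_p}
+\big(\E\|u_0\|^p_{H^{1-2/p}_p}\big)^{1/p}.
$$
We have two solvability theorems, one for each of the two norms.

\begin{thm}\label{t:L}
Let Assumption \ref{a:1} hold and put $p_*=1+1/\kappa$.

(i) Let $2\leq p<p_*$, and suppose that Assumption \ref{a:2}$(p)$ holds and
$\cD_p<\infty$. Then \eqref{e:main} has exactly one solution $u\in\bH^1_p$, and
$$
\|u\|_{\bH^1_p}\leq N(d,p,\kappa,\theta,L,T)\,\cD_p .
$$

(ii) Let $\bar b,b,c,\mu$ vanish. Suppose that, for some $q>p_*$, Assumption
\ref{a:2}$(q)$ holds and $\cD_2+\cD_q<\infty$. Then the solution $u\in\bH^1_2$ satisfies
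$$
\sup_{\ell>0}\ \ell^{p_*}\,\E\big|\{(t,x):|Du(t,x)|>\ell\}\big|<\infty .
$$
\end{thm}

In the second theorem the gradient may multiply all the $Z^k$. Only second moments of
the noise are needed, and $\mu$ and $g$ need no smoothness.

\begin{thm}\label{t:M}
Let Assumption \ref{a:1} hold and let $2\leq p<1+1/\kappa$. Whenever the right side
below is finite, \eqref{e:main} has exactly one solution $u\in\bM^1_p$, and
$$
\|u\|_{\bM^1_p}\leq N(d,p,\kappa,\theta,L,T)\Big(\sum_{i=0}^d\|f^i\|_{\bM_p}
+\|g\|_{\bM_p}+\big\|(\E|u_0|^2)^{1/2}\big\|_{L^p}\Big).
$$
\end{thm}

We turn to necessity. Suppose that $W=(Z^1,\dots,Z^{d_1})$ is a Wiener process. By an
\emph{isotropic class} we mean a nonempty compact set $\cK$ of pairs
$(a,\sigma)\in\bR^{d\times d}\times\bR^{d\times d_1}$, each with
$(a-\alpha)\xi\cdot\xi>0$ for $\xi\neq0$, which is invariant under
$(a,\sigma)\mapsto(OaO^*,O\sigma)$ for all orthogonal matrices $O$. Define
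$\kappa(\cK)\in[0,1)$ by
\begin{equation}\label{e:kK}
1-\kappa(\cK)^2=\max_{\theta>0}\ \min_{(a,\sigma)\in\cK,\ |\xi|=1}\
\frac{4\theta\,(a-\alpha)\xi\cdot\xi}{|a\xi+\theta\xi|^2}.
\end{equation}
The maximum is attained, because the minimum is a positive continuous function of
$\theta$ that tends to zero at $0$ and at $\infty$.

\begin{thm}\label{t:sharp}
Let $\cK$ be an isotropic class with $\kappa(\cK)>0$, let $p=1+1/\kappa(\cK)$, and let
$0\neq u_0\in C_c^\infty(\bR^d)$. There are predictable coefficients $(a,\sigma)$ with
values in $\cK$ such that the solution $u\in\bH^1_2$ of
\begin{equation}\label{e:hom}
du=D_i(a^{ij}u_{x^j})\,dt+\sigma^{ik}u_{x^i}\,dW^k_t,\qquad u(0)=u_0,
\end{equation}
satisfies $\int_0^T\int_{\bR^d}|Du|^p\,dxdt=\infty$ almost surely.
\end{thm}

\begin{cor}\label{c:iff}
Let $\cK$ be an isotropic class and $p\geq2$. Equation \eqref{e:hom} is solvable in
$\bH^1_p$ for all predictable $\cK$-valued coefficients and all $u_0\in C_c^\infty(\bR^d)$
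if and only if $(p-1)\kappa(\cK)<1$. Equivalently, there is $\theta>0$ such that
\eqref{e:ppar} holds for all $(a,\sigma)\in\cK$ and $|\xi|=1$.
\end{cor}

Our last result gives the best constant in the basic inequality of \cite{Kr99}.

\begin{thm}\label{t:const}
Let $p>2$, $\cW\neq\emptyset$ and $g\in\bL_p$. The solution of
$du=\Delta u\,dt+\sum_{k\in\cW}g^k\,dZ^k_t$, $u(0)=0$, satisfies
$$
\|Du\|_{\bL_p}\leq\frac{p-1}{\sqrt2}\,\|g\|_{\bL_p}.
$$
For every $d$ and $T$ the constant is the best possible, even for a single Wiener process.
\end{thm}

\begin{remark}\label{r:ex}\rm
(i) Consider the class \eqref{e:usual} with $\delta<K$. For $\theta=K$ the quotient in
\eqref{e:kK} is at least $\delta/K$, since $|a\xi+K\xi|\leq2K|\xi|$. For $a=KI$ and
$|\sigma^*\xi|^2=2(K-\delta)$ it equals $4\theta\delta/(K+\theta)^2\leq\delta/K$.
Hence $\kappa=\sqrt{1-\delta/K}$, and the exact range is
$$
2\leq p<1+\sqrt{K/(K-\delta)} .
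$$
The same computation applies to the subclass with $d_1=1$, $a=KI$ and
$|\sigma|^2=2(K-\delta)$. So the range is exact for non-divergence form equations too.
In particular, for $a=I$ and $|\sigma|\leq s<\sqrt2$ we have $\kappa=s/\sqrt2$.

(ii) For $a=\eps I+\alpha$ with $\alpha\leq\beta I$, the same argument gives the exact
range $2\leq p<1+\sqrt{1+\eps/\beta}$. Here $a-\alpha$ is constant, so the critical
exponent is not determined by $a-\alpha$.

(iii) For $d\geq2$ the bound $1+1/\kappa$ in Theorem \ref{t:M} cannot be raised either.
This follows from Meyers' example \cite{Me}. Put $\gamma=(1-\kappa)/(1+\kappa)$ and
$y=(x^1,x^2)$. Let $a$ have the eigenvalues $1/\gamma$ and $\gamma$ in the radial and
angular directions of the $y$-plane, and $1$ in the other directions. Then
\eqref{e:beltrami} holds with $\theta=1$ and $\sigma=0$, and $v=|y|^{\gamma-1}x^1$
solves $\dv(aDv)=0$. If $\phi\in C_c^\infty(\bR)$ equals $1$ near zero, then
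$u=tv\prod_i\phi(x^i)$ has bounded compactly supported data, but
$Du\notin\bM_{1+1/\kappa}$. We do not know the exact range in $\bM_p$ for each
individual class $\cK$.
\end{remark}

\begin{remark}\rm
(i) The condition $\sigma^{ik}=0$ for $k\notin\cW$ cannot be dropped from Theorem
\ref{t:L} when $p>2$. Consider $du=u_{xx}dt+\sigma u_xdZ^1_t$ with a constant
$\sigma\in(0,1)$ and $\nu_1\neq0$. Then $\hat u(t,\xi)=e^{-t\xi^2}e_t(\xi)\hat u_0(\xi)$,
where $e(\xi)$ is the stochastic exponential of $i\sigma\xi Z^1$. We have
$$
\E|e_t(\xi)|^p\geq\E\prod_{s\leq t}\big(1+|\sigma\xi\Delta Z^1_s|^2\big)^{p/2}
\geq\exp\Big(t|\sigma\xi|^p\int|z|^p\,\nu_1(dz)\Big).
$$
Apply a bound $\|u\|_{\bL_p}\leq N\|u_0\|_{H^1_p}$ to $u_0=e^{i\xi x}\phi(\eps x)$ with
$\hat\phi\in C_c^\infty$, and let $\eps\to0$. Fatou's lemma gives
$\int_0^Te^{-pt\xi^2}\E|e_t(\xi)|^pdt\leq N(1+|\xi|)^p$, which is false for large $\xi$.

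(ii) We ask for $1-2/p$ derivatives of $\wt g$, whereas the preprint \cite{CK2} allows
any $\eps>0$. However, the exponent $q$ in the proof of Lemma 3.2 there exists only if
$\eps>1-2/p$, and functions with frequencies near $n\to\infty$ show that the lemma
requires $\eps\geq1-2/p$. We do not use that lemma.
\end{remark}

\section{SPDEs with constant coefficients}

This section is about the equation
\begin{equation}\label{e:heat}
dv=(\Delta v-\lambda v+\dv X')\,dt+2^{-1/2}X''_k\,dZ^k_t,\qquad v(0)=0,
\end{equation}
where $\lambda\geq0$ and $X=(X',X'')\in\bL_2$ has values in $\bR^d\times\ell^2$. Put
$T_t=e^{t(\Delta-\lambda)}$ and
$$
J_0f(t)=\int_0^tT_{t-s}f(s)\,ds,\qquad J_kf(t)=\int_0^tT_{t-s}f(s)\,dZ^k_s,\qquad
Jg=\sum_{k\geq1}J_kg^k ,
$$
always taking predictable versions. These operators commute with derivatives in $x$. By
Plancherel's theorem and It\^o's isometry, $J_0:\bL_2\to\bH^2_2$ and
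$J:\bL_2\to\bH^1_2$ are bounded. The solution of \eqref{e:heat} is $v=\cV X$, and the
quantity we estimate is $\cS X$, where
$$
\cV X:=\dv J_0X'+2^{-1/2}JX'',\qquad \cS X:=X'+2D\cV X .
$$

We begin with two abstract lemmas. Let $(E,m)$ be a $\sigma$-finite measure space and
let $H,H_1$ be real Hilbert spaces. Functions on $E$ are strongly measurable, and
$\<\cdot,\cdot\>$ is the inner product in $L^2$. We consider bounded linear operators
$R:L^2(E;H)\to L^2(E;H)$ and $S:L^2(E;H)\to L^2(E;H_1)$ with the following properties.
\begin{description}
\item{(a)} $\<R\psi,\psi\>\geq0$ for all $\psi$.
\item{(b)} If $\psi\in L^1\cap L^2$, $|\eta|\leq1$ and $\eta\cdot R\psi=|R\psi|$ a.e.,
then $\int\eta\cdot\psi\,dm\geq0$.
\item{(c)} $\|S\psi\|_2\leq\|\psi\|_2$ for all $\psi$.
\item{(d)} For all $\psi$, $|S\psi|\leq|\psi|$ a.e.\ on the set $\{R\psi=0\}$.
\end{description}
The first lemma is a vector-valued, nonsymmetric form of the decomposition in \cite{OSS}.

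\begin{lemma}\label{l:dec}
Assume (a) and (b). Every $Y\in L^1\cap L^2(E;H)$ can be written as $Y=\beta+\psi$ with
$\beta,\psi\in L^1\cap L^2$ and
$$
|\beta|\leq1,\qquad \beta\cdot R\psi=|R\psi|\quad\hbox{a.e.},\qquad\|\psi\|_2\leq\|Y\|_2 .
$$
\end{lemma}

\pf Take sets $E_n\uparrow E$ of finite measure and put
$C_n=\{\eta\in L^2:|\eta|\leq1_{E_n}\}$. This set is closed and convex, and $R+1/n$ is
coercive by (a). By the Lions--Stampacchia theorem \cite[Theorem II.2.1]{KS} there is
$\beta_n\in C_n$ such that, with $w_n=R(Y-\beta_n)$,
\begin{equation}\label{e:vi}
\<w_n-\beta_n/n,\ \eta-\beta_n\>\leq0\qquad\hbox{for all }\eta\in C_n .
\end{equation}
Thus $\beta_n$ is the projection of $nw_n$ onto $C_n$, that is,
$\beta_n=1_{E_n}nw_n/(1\vee n|w_n|)$. Property (b) with $\eta=w_n/|w_n|$ gives
$$
\|\beta_n\|_2^2\leq\|\beta_n\|_1=\int\eta\cdot\beta_n\,dm\leq\int\eta\cdot Y\,dm\leq\|Y\|_1 .
$$
So a subsequence converges weakly in $L^2$ to some $\beta\in L^1$ with $|\beta|\leq1$.
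Put $\psi=Y-\beta$ and $w=R\psi$. By (a), the function $\beta\mapsto\<R\beta,\beta\>$ is
convex, hence weakly lower semicontinuous. Therefore
$\limsup\<w_n,\beta_n\>\leq\<w,\beta\>$, and \eqref{e:vi} yields
$\<w,\eta\>\leq\<w,\beta\>$ for all $\eta\in\bigcup_jC_j$. Taking
$\eta=1_{E_j}w/|w|$ and $j\to\infty$, we get $\int|w|\,dm\leq\int\beta\cdot w\,dm<\infty$.
Hence $\beta\cdot w=|w|$ a.e. Finally, (b) with $\eta=\beta$ gives
$\<\beta,\psi\>\geq0$, and so $\|\psi\|_2\leq\|Y\|_2$. \qed

\begin{lemma}\label{l:abs}
Assume (a)--(d). Let $p>2$, $X\in L^2(E;H_1)$, $Y=S^*X$ and $s=|X|+|Y|$. For $\ell>0$ put
$\phi_\ell(s)=\int_0^\ell\tau^{p-3}(s-\tau)_+\,d\tau$. Then
\begin{equation}\label{e:level}
\ell^{p-2}\int(s-\ell)_+^2\,dm\leq2\int\big((p-1)|X|-|Y|\big)\phi_\ell(s)\,dm .
\end{equation}
Moreover, $\|Y\|_p\leq(p-1)\|X\|_p$.
\end{lemma}

\pf {\bf Step 1}. Define
$$
U_\tau(X,Y)=(|X|+|Y|-\tau)_+\,(|Y|-|X|-\tau),
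$$
and note that $|U_\tau(X,Y)|\leq2(|X|+|Y|)^2$. We claim that
\begin{equation}\label{e:U}
\int U_\tau(X,S^*X)\,dm\leq0\qquad\hbox{for all }\tau>0 .
\end{equation}
By homogeneity we may take $\tau=1$. It suffices to show that, for every
$Y\in L^1\cap L^2$,
\begin{equation}\label{e:U2}
\int U_1(X,Y)\,dm\leq2\|Y-S^*X\|_2\|Y\|_2 ,
\end{equation}
because we can then let $Y\to S^*X$ in $L^2$.

Write $Y=\beta+\psi$ as in Lemma \ref{l:dec}. Put $\eta=\beta$ on $\{R\psi\neq0\}$ and
$\eta=-\psi/|\psi|$ on $\{R\psi=0\}$, and set
\begin{align*}
\Lambda&=|Y|^2-|\beta|^2+|X-S\psi|^2-|X|^2-2\eta\cdot\psi\\
&=2Y\cdot\psi-2X\cdot S\psi+|S\psi|^2-|\psi|^2-2\eta\cdot\psi .
\end{align*}
By (b) and (c), $\int\Lambda\,dm\leq2\<Y-S^*X,\psi\>$. So \eqref{e:U2} follows once we
know that $U_1\leq\Lambda$ a.e. Put $V=(1-|Y|)^2-|X|^2$. Then $U_1=V$ if
$|X|\geq1-|Y|$, and $U_1=0\leq V$ otherwise.

Where $R\psi\neq0$ we have $|\beta|=1$, so $|\psi|\geq\big||Y|-1\big|$ and
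$$
\Lambda=|\psi|^2+|X-S\psi|^2-|X|^2\geq V\geq U_1 .
$$
Where $R\psi=0$ we put $r=|Y|+|\psi|$. Then
$|\beta|^2\leq(r\wedge1)^2\leq2r-1+(1-r)_+^2$, and (d) gives
$|X-S\psi|\geq(|X|-|\psi|)_+$. Since $-2\eta\cdot\psi=2|\psi|$, we obtain
$$
\Lambda\geq V+(|X|-|\psi|)_+^2-(1-|Y|-|\psi|)_+^2 .
$$
If $|X|\geq1-|Y|$, the right side is at least $V=U_1$. If $|X|<1-|Y|$, it is at least
$0=U_1$, because $t^2-(t-|\psi|)_+^2$ is nondecreasing in $t\geq0$. This proves
\eqref{e:U}.

{\bf Step 2}. Now let $Y=S^*X$. A direct computation gives
$$
p\,\tau^{p-3}U_\tau(X,Y)=\frac{\partial}{\partial\tau}\big[\tau^{p-2}(s-\tau)_+^2\big]
+2\big(|Y|-(p-1)|X|\big)\tau^{p-3}(s-\tau)_+ .
$$
We integrate over $(0,\ell)\times E$ and use \eqref{e:U} to get \eqref{e:level}.

Suppose that $X\in L^p$. Since $(p-1)|X|-|Y|=p|X|-s$, \eqref{e:level} implies
$$
\int s\phi_\ell(s)\,dm\leq p\int|X|\phi_\ell(s)\,dm
\leq\frac12\int s\phi_\ell(s)\,dm+p\int|X|\phi_\ell(2p|X|)\,dm .
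$$
These integrals are finite because $\phi_\ell(s)\leq N(\ell,p)s$. As $\ell\uparrow\infty$
we have $\phi_\ell(s)\uparrow s^{p-1}/((p-1)(p-2))$. Hence $s\in L^p$, and then
\eqref{e:level} gives $\int(|Y|-(p-1)|X|)s^{p-1}dm\leq0$. It remains to use Burkholder's
elementary inequality \cite{Bu}, valid for $x,y\geq0$ and $p\geq2$:
$$
y^p-(p-1)^px^p\leq p(1-1/p)^{p-1}\big(y-(p-1)x\big)(x+y)^{p-1}.
$$
\qed

The next lemma is the source of property (d). Let
$\sH=L^2(\Omega\times(0,T),\cP,dP\,dt)$, and define bounded operators on $\sH$ by
$I_0f(t)=\int_0^tf\,ds$ and $I_kf(t)=\int_0^tf\,dZ^k_s$.

\begin{lemma}\label{l:loc}
(i) The adjoint $I_0^*$ is injective.

(ii) If $k\in\cW$ and $\rho\in\sH$, then $I_k^*\rho=0$ a.e.\ on the set
$\{(\omega,t):I_0^*\rho=0\}$.
\end{lemma}

\pf (i) For $f\in\sH$, the averages $\eps^{-1}\int_{(t-\eps)_+}^tf\,ds$ lie in the range
of $I_0$ and converge to $f$. So this range is dense.

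(ii) Let $M$ be the c\`adl\`ag martingale $\E[\int_0^T\rho\,ds\,|\,\cF_t]$, let $M^c$ be
its continuous martingale part, and put $y_t=M_t-\int_0^t\rho\,ds$. For $f\in\sH$,
$$
\<I_0f,\rho\>=\E\int_0^Tf_ty_t\,dt,\qquad
\<I_kf,\rho\>=\E\Big[M_T\int_0^Tf\,dZ^k\Big]=\E\int_0^Tf\,d\<M^c,Z^k\> ,
$$
where the last equality uses the continuity of $Z^k$. Thus $I_0^*\rho=y_{t-}$ and
$(I_k^*\rho)\,dt=d\<M^c,Z^k\>$. By the Kunita--Watanabe inequality,
$|I_k^*\rho|^2dt\leq d\<M^c\>$. The occupation time formula for the semimartingale $y$
(see \cite[Section IV.7]{Pr}) gives $\int_0^T1_{\{y_{t-}=0\}}\,d\<M^c\>=0$, and (ii)
follows. \qed

We can now prove the central estimate of the paper.

\begin{thm}\label{t:S}
Let $\lambda\geq0$, $p\geq2$ and $X\in\bL_2$.

(i) We have $\|\cS X\|_{\bM_p}\leq(p-1)\|X\|_{\bM_p}$.

(ii) If $X''_k=0$ for all $k\notin\cW$, then $\|\cS X\|_{\bL_p}\leq(p-1)\|X\|_{\bL_p}$.
If also $p>2$, then \eqref{e:level} holds with $Y=\cS X$ and $dm=dP\,dt\,dx$.
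\end{thm}

\pf {\bf Step 1}. Let $v=\cV X$. It\^o's formula for the square of the norm \cite{GK} gives
$$
0\leq\E\|v(T)\|_{L^2}^2=-2\<Dv+X',Dv\>-2\lambda\|v\|_{\bL_2}^2+\tfrac12\|X''\|_{\bL_2}^2 .
$$
Therefore $\|\cS X\|_{\bL_2}^2=\|X'\|_{\bL_2}^2+4\<Dv+X',Dv\>\leq\|X\|_{\bL_2}^2$. This
settles the case $p=2$.

For $p>2$ we apply Lemma \ref{l:abs} with $S=\cS^*$ and with $R=J_0^*$ acting on each
component. We regard $\bL_2$ as an $L^2$-space over $E$ in two ways:
\begin{description}
\item{for (i):} $E=\bR^d$, $H=\sH^d$, and
$H_1=L^2(\Omega\times(0,T),\cP;\bR^d\times\ell^2)$;
\item{for (ii):} $E=\Omega\times(0,T)\times\bR^d$ with the $\sigma$-field
$\cP\otimes\cB(\bR^d)$, $H=\bR^d$, and $H_1=\bR^d\times\ell^2(\cW)$.
\end{description}
In the second case $\cS$ is restricted to $H_1$-valued functions before its adjoint is
taken. Property (c) has just been proved.

{\bf Step 2}. Property (a) holds because, for $v=J_0f$,
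$$
\<v,f\>=\tfrac12\E\|v(T)\|_{L^2}^2+\|Dv\|_{\bL_2}^2+\lambda\|v\|_{\bL_2}^2 .
$$
For (b), put $\Theta_rf(t)=1_{t>r}T_rf(t-r)$. This is a strongly continuous semigroup on
$\bL_2$ which vanishes for $r\geq T$, and $J_0=\int_0^T\Theta_r\,dr$. In both settings
$\Theta_r$ does not increase the norm of $L^\infty(E;H)$. By duality, $\Theta_r^*$ does
not increase the norm of $L^1(E;H)$.

Let $\psi$ and $\eta$ be as in (b). Then $w=R\psi$ belongs to $L^1$. Put
$$
\psi_r=\frac1r\int_0^r\Theta_s^*\psi\,ds=\frac1r\,(w-\Theta_r^*w).
$$
We have $r\int\eta\cdot\psi_r\,dm\geq\|w\|_1-\|\Theta_r^*w\|_1\geq0$. As $r\to0$,
$\psi_r\to\psi$ in $L^2$, while $\|\psi_r\|_1\leq\|\psi\|_1$. By Scheff\'e's lemma, applied
along an a.e.\ convergent subsequence, the convergence also holds in $L^1$. This gives (b).

{\bf Step 3}. Let $\psi\in\bL_2$, $w=J_0^*\psi$ and $r_k=J_k^*\psi$. The adjoints also
commute with derivatives in $x$, so $w\in\bH^2_2$ and $r_k\in\bH^1_2$. From the
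definition of $\cS$,
\begin{equation}\label{e:adj}
S\psi=\big(\psi+2D\dv w,\ (-\sqrt2\dv r_k)_k\big),
\end{equation}
where $k$ runs over all indices in case (i) and over $\cW$ in case (ii).

For $f\in\bH^2_2$ and $k\geq0$ we have $J_kf=I_kf+J_0(\Delta-\lambda)I_kf$, since both
sides solve the same equation. Taking adjoints, we find
$$
w=I_0^*\rho,\qquad r_k=I_k^*\rho,\qquad\hbox{where }\rho=\psi+(\Delta-\lambda)w .
$$
Here the operators $I_k^*$ act on each component and for almost every $x$ separately.

Let $A$ be the set $\{R\psi=0\}$, regarded as a subset of $\Omega\times(0,T)\times\bR^d$.
Part (i) of Lemma \ref{l:loc} in the first setting, and part (ii) in the second, show that
the functions $r_k$ in \eqref{e:adj} vanish a.e.\ on $A$. The gradient of a Sobolev
function on $\bR^d$ vanishes a.e.\ on its zero set. Applying this for fixed $(\omega,t)$
to $r_k$, $w$ and $Dw$, we get $Dr_k=0$ and $D^2w=0$ a.e.\ on $A$. Hence
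$S\psi=(\psi,0)$ a.e.\ on $A$, which gives (d). \qed

Lower order terms and data need only estimates with unspecified constants. Let $\bX$ be
$\bL_p$ or $\bM_p$ with $p\geq2$. For $\lambda\geq1$ we equip $\bX^1$ with the norm
$$
[u]_\lambda=\|Du\|_{\bX}+\lambda^{1/2}\|u\|_{\bX}.
$$
Since $\bX\cap\bL_2$ is dense in $\bX$, the operators in Theorem \ref{t:S} and in the
next lemma extend by continuity.

\begin{lemma}\label{l:low}
The following hold with constants independent of $\lambda\geq1$.

(i) $[J_0f]_\lambda\leq N\lambda^{-1/2}\|f\|_{\bX}$ and
$[\cV X]_\lambda\leq N\|X\|_{\bX}$. If $\bX=\bL_p$, we assume here that $X''_k=0$ for
$k\notin\cW$.

(ii) If $\bX=\bL_p$ and $\sup_k\int|z|^p\nu_k(dz)\leq L$, then
$[Jg]_\lambda\leq N\|g\|_{\bH^{1-2/p}_p}+N\lambda^{1/2-1/p}\|g\|_{\bL_p}$.

(iii) $\|T_\cdot u_0\|^p_{\bH^1_p}\leq N\E\|u_0\|^p_{H^{1-2/p}_p}$ and
$\|T_\cdot u_0\|_{\bM^1_p}\leq N\|(\E|u_0|^2)^{1/2}\|_{L^p}$.
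\end{lemma}

\pf (i) The kernels of $T_r$ and $DT_r$ have $L^1$-norms $e^{-\lambda r}$ and
$Nr^{-1/2}e^{-\lambda r}$. Since $J_0=\int_0^T\Theta_r\,dr$, Minkowski's inequality gives
the first estimate. Next use It\^o's isometry if $\bX=\bM_p$, and the
Burkholder--Davis--Gundy inequality if $\bX=\bL_p$. Together with Minkowski's inequality
in $L^{p/2}$, this gives
$$
\|JX''\|_{\bX}^2\leq N\int_0^T\|\Theta_rX''\|_{\bX}^2\,dr\leq N\lambda^{-1}\|X''\|_{\bX}^2 .
$$
Hence $\lambda^{1/2}\|\cV X\|_{\bX}\leq N\|X\|_{\bX}$. The gradient
$2D\cV X=\cS X-X'$ is bounded by Theorem \ref{t:S}.

(ii) We use three known inequalities:
\begin{gather}
\E\Big|\int_0^th^k\,dZ^k\Big|^p\leq N\E\Big(\int_0^t|h|^2ds\Big)^{p/2}
+NL\sum_k\E\int_0^t|h^k|^p\,ds,\label{e:ku}\\
\int_0^T\!\!\int_{\bR^d}\Big(\int_0^t|De^{(t-s)\Delta}g(s)|^2ds\Big)^{p/2}dxdt
\leq N\int_0^T\!\!\int_{\bR^d}|g|^p\,dxdt,\label{e:lp}\\
\int_0^T\|e^{r\Delta}h\|^p_{H^1_p}\,dr\leq N\|h\|^p_{H^{1-2/p}_p}.\label{e:tr}
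\end{gather}
The first is Kunita's inequality \cite{Ku}, and the second is \cite[Lemma 4.1]{Kr99}. The
third follows from the semigroup description of $B^{1-2/p}_{pp}$ and the inclusion
$H^\gamma_p\subset B^\gamma_{pp}$ for $p\geq2$; see \cite{T}. Apply \eqref{e:ku} to
$DJg(t,x)$ and integrate in $(t,x)$. By \eqref{e:lp}, \eqref{e:tr} and
$\sum_k|h^k|^p\leq|h|^p$, we get $\|DJg\|_{\bL_p}\leq N\|g\|_{\bH^{1-2/p}_p}$. Applying
\eqref{e:ku} to $Jg(t,x)$ gives
$\|Jg\|^p_{\bL_p}\leq N(\lambda^{-p/2}+\lambda^{-1})\|g\|^p_{\bL_p}$.

(iii) The first bound is \eqref{e:tr}. The second follows from the Littlewood--Paley
inequality $\|(\int_0^\infty|De^{t\Delta}h|^2dt)^{1/2}\|_{L^p}\leq N\|h\|_{L^p}$ for
functions $h$ with values in the Hilbert space $L^2(\Omega)$; see
\cite[Chapters II and IV]{St}. \qed

\section{Proof of Theorem \ref{t:L} and Theorem \ref{t:M}}

Replacing $u(t,x)$ by $u(t,\sqrt\theta x)$ changes $(a,\sigma)$ into
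$(a/\theta,\sigma/\sqrt\theta)$. So we assume that $\theta=1$. Let $2\leq p<1+1/\kappa$.
We take $\bX=\bL_p$ for Theorem \ref{t:L}, in which case $\sigma^{ik}=0$ for
$k\notin\cW$, and $\bX=\bM_p$ for Theorem \ref{t:M}. The leading terms of the equation
correspond to the operator
$$
\cA u=\cV\big((a-I)Du,\ \sqrt2\,\sigma^*Du\big).
$$

\begin{lemma}\label{l:inv}
The operator $I-\cA$ is invertible on $\bX^1$, and
$[(I-\cA)^{-1}z]_\lambda\leq N[z]_\lambda$ with $N$ independent of $\lambda\geq1$.
\end{lemma}

\pf Since $a\xi\cdot\xi\geq0$, we have $|(a+I)\xi|\geq|\xi|$. Define a pointwise linear
map $\cM$ by
$$
\cM Y=\big((a-I)\xi,\ \sqrt2\,\sigma^*\xi\big),\qquad\hbox{where }\xi=(a+I)^{-1}Y .
$$
By \eqref{e:beltrami}, $|\cM Y|\leq\kappa|Y|$. If $u=\cA u+z$, then $Y=(a+I)Du$ satisfies
\begin{equation}\label{e:fix}
Y=\cS\cM Y+2Dz,\qquad u=\cV\cM Y+z .
\end{equation}
Conversely, \eqref{e:fix} implies $2Du=Y-(a-I)(a+I)^{-1}Y=2(a+I)^{-1}Y$, and hence
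$u=\cA u+z$. By Theorem \ref{t:S}, the norm of $\cS\cM$ on $\bX$ is at most
$(p-1)\kappa<1$. So the first equation in \eqref{e:fix} has the unique solution
\begin{equation}\label{e:neu}
Y=2\sum_{n\geq0}(\cS\cM)^nDz,\qquad\|Y\|_{\bX}\leq\frac{2\|Dz\|_{\bX}}{1-(p-1)\kappa}.
\end{equation}
The bound for $[u]_\lambda$ now follows from Lemma \ref{l:low}(i). \qed

\noindent{\bf Proof of Theorem \ref{t:L}(i) and Theorem \ref{t:M}.}
Multiply $u$, $f^i$ and $g$ by $e^{-\lambda t}$, keeping the same letters. This adds
$-\lambda u$ to the drift. The resulting equation is equivalent to
\begin{equation}\label{e:mild}
u=\cA u+\cB u+z,
\end{equation}
where
$$
\cB u=D_iJ_0(\bar b^iu)+J_0(b^iu_{x^i}+cu)+J(\mu u),\qquad
z=T_tu_0+D_iJ_0f^i+J_0f^0+Jg .
$$
Indeed, for $u\in\bX^1$ the right side of \eqref{e:mild} solves the stochastic heat
equation with the corresponding free terms, by approximation from $\bL_2$. Solutions of
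that equation are unique in $\bX^1$, since the difference of two is almost surely a
tempered solution of $v_t=\Delta v-\lambda v$ with zero initial value.

By Lemma \ref{l:low}, $[z]_\lambda$ is at most $N(\lambda)$ times the norm of the data.
When $\bX=\bL_p$, we use here part (i) of the lemma for $g-\wt g$ and part (ii) for
$\wt g$. We claim that
\begin{equation}\label{e:B}
[\cB u]_\lambda\leq N\lambda^{-1/p}[u]_\lambda .
\end{equation}
Lemma \ref{l:low}(i) bounds every term of $\cB u$ by $N\lambda^{-1/2}[u]_\lambda$, except
for $J(\wt\mu u)$ when $\bX=\bL_p$. For that term we use Lemma \ref{l:low}(ii) and the
interpolation inequality
$$
\|\wt\mu u\|_{\bH^{1-2/p}_p}\leq N\|\wt\mu u\|_{\bH^1_p}^{1-2/p}\|\wt\mu u\|_{\bL_p}^{2/p}
\leq N\lambda^{-1/p}[u]_\lambda .
$$
This proves \eqref{e:B}. By Lemma \ref{l:inv}, we can fix $\lambda$ so large that
$(I-\cA)^{-1}\cB$ has norm at most $1/2$. Then \eqref{e:mild} has exactly one solution in
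$\bX^1$, and $[u]_\lambda\leq N[z]_\lambda$. \qed

\begin{remark}\label{r:cons}\rm
Solutions with the same data in any two of the spaces $\bH^1_p$, $\bM^1_q$
($2\leq p,q<\infty$) coincide. To see this, multiply their difference by
$(1+|x|^2)^{-d}$. The product lies in $\bH^1_2$ and solves an equation of the form
\eqref{e:main} with the same $a$ and $\sigma$, bounded lower order coefficients and zero
data. It vanishes by Theorem \ref{t:M} with $p=2$.
\end{remark}

\noindent{\bf Proof of Theorem \ref{t:L}(ii).}
Write $p=p_*$ and take $\lambda=1$. Now $\cB=0$, so \eqref{e:fix} holds. By Lemma
\ref{l:low}, $h:=2|Dz|\in\bL_2\cap\bL_q$. The series \eqref{e:neu} shows that
$Y\in\bL_r$ for $2\leq r<p$. Put $X=\cM Y$ and $s=|X|+|\cS X|$. Then $s\in\bL_r$ for the
same $r$. Since $(p-1)\kappa=1$,
$$
(p-1)|X|-|\cS X|\leq|Y|-|\cS X|\leq h .
$$
So \eqref{e:level}, with $dm=dP\,dt\,dx$, gives
$$
\ell^p\,m\{s>2\ell\}\leq\ell^{p-2}\int(s-\ell)_+^2\,dm\leq N\int hs^{p-1}\,dm .
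$$
Choose $q_1\in(p,q]$ so close to $p$ that $r=(p-1)q_1/(q_1-1)$ lies in $[2,p)$. By
H\"older's inequality, the last integral is at most
$\|h\|_{\bL_{q_1}}\|s\|_{\bL_r}^{p-1}<\infty$. The assertion follows, because
$|Du|\leq|Y|\leq s+h$ and $h\in\bL_p$. \qed

\section{Proof of Theorem \ref{t:sharp} and Theorem \ref{t:const}}

Fix an isotropic class $\cK$ with $\kappa=\kappa(\cK)>0$, and put $p=1+1/\kappa>2$. After
a dilation in $x$ we may assume that the maximum in \eqref{e:kK} is attained at
$\theta=1$.

If $dv=\dv F\,dt+G^k\,dW^k_t$, we call $(Dv,F,G)$ a \emph{field} of $v$. Its values are
points $\zeta=(\xi,F,G)$ of $\bR^d\times\bR^d\times\bR^{d_1}$. On this space we also use
the coordinates
$$
X=(X',X'')=(F-\xi,\sqrt2\,G),\qquad Y=F+\xi,
$$
and we write $\zeta=[X,Y]$ and $|\zeta|^2=|X|^2+|Y|^2$. We say that $\zeta$ is
\emph{null} if $|X|=|Y|$, that is, if $2F\cdot\xi=|G|^2$. A solution of \eqref{e:hom} has
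a field with values in the closed cone
$$
\cC=\{(\xi,a\xi,\sigma^*\xi):\ \xi\in\bR^d,\ (a,\sigma)\in\cK\}.
$$

A \emph{laminate} starting from $\bar\zeta$ is a finite sum
$\pi=\sum_j\pi_j\delta_{\zeta_j}$ obtained from $\delta_{\bar\zeta}$ by finitely many
splittings. A splitting replaces the mass $\delta_\zeta$ in one term by
\begin{equation}\label{e:split}
(1-s)\,\delta_{\zeta+sB}+s\,\delta_{\zeta-(1-s)B},\qquad 0<s<1,\quad B\hbox{ null}.
\end{equation}
For an interval $\Gamma\subset(0,T]$, let $\cE(\Gamma)\subset\bL_2$ be the linear space of
fields $(Dv,F,G)$ such that $v\in\bH^1_2$ and $v,F,G$ vanish for $t$ outside a nonrandom
compact subset of the interior of $\Gamma$. The first lemma shows that laminates can be
realized by such fields. We write $A(\omega)=\{(t,x):(\omega,t,x)\in A\}$.

\begin{lemma}\label{l:real}
Let $Q\subset\Gamma\times\bR^d$ be a bounded Borel set, let
$\pi=\sum_j\pi_j\delta_{\zeta_j}$ be a laminate starting from $\bar\zeta$, and let
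$\eps>0$. There is a partition of $\Omega\times Q$ into predictable sets $A_j$ such that
$$
\dist_{\bL_2}\Big(\sum_j(\zeta_j-\bar\zeta)1_{A_j},\ \cE(\Gamma)\Big)<\eps,\qquad
\E\big|\,|A_j(\omega)|-\pi_j|Q|\,\big|<\eps\quad\hbox{for all }j .
$$
\end{lemma}

\pf We use induction on the number of splittings. Let $A$ be the set attached to the term
that is split by \eqref{e:split}, and let $B=(\xi,F,G)$. Define the phase
$$
\varphi=\xi\cdot x+G\cdot W_t\quad\hbox{if }\xi\neq0,\qquad\varphi=t\quad\hbox{if }\xi=0 .
$$
For every $\omega$, every bounded measurable $1$-periodic $h$ and every
$\rho\in L^1(dtdx)$,
\begin{equation}\label{e:avg}
\lim_{n\to\infty}\iint\rho\,h(n\varphi)\,dxdt=\int_0^1h(r)\,dr\iint\rho\,dxdt .
\end{equation}
This is the Riemann--Lebesgue lemma for periodic functions. When $\xi\neq0$ we apply it in
$x$ for fixed $t$, where it holds uniformly over translations of $h$.

Let $h$ equal $s$ on $[0,1-s)$ and $s-1$ on $[1-s,1)$, so that it has mean zero. Divide
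$A$ into two predictable sets according to the value of $h(n\varphi)$. By \eqref{e:avg}
and dominated convergence, the measures of their sections tend to $(1-s)|A(\omega)|$ and
$s|A(\omega)|$ in $L^1(\Omega)$. It remains to show that
$$
\dist_{\bL_2}\big(1_Ah(n\varphi)B,\ \cE(\Gamma)\big)\to0 .
$$

First approximate $1_A$ in $\bL_2$ by a predictable $\chi$ that is smooth in $(t,x)$, has
derivatives bounded uniformly in $\omega$, and vanishes outside a fixed compact subset of
the interior of $\Gamma\times\bR^d$. Such a $\chi$ is obtained by cutting off and then
mollifying with a kernel that uses only the past in $t$. Next approximate $h$ in
$L^2(0,1)$ by a smooth periodic function of mean zero. By \eqref{e:avg}, the errors so
made are small for all large $n$. Thus it suffices to treat $\chi h(n\varphi)B$ with $\chi$
and $h$ smooth. Let $h_1,h_2$ be periodic functions with $h_2'=h_1$ and $h_1'=h$.

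If $\xi=0$, then $G=0$ because $B$ is null. Put $U=n^{-1}\chi h_1(nt)F$ and $v=\dv U$.
Then $(Dv,U_t,0)$ lies in $\cE(\Gamma)$ and equals $\chi h(nt)B+O(1/n)$.

If $\xi\neq0$, put $U=n^{-2}\chi h_2(n\varphi)\xi/|\xi|^2$ and $v=\dv U$. By It\^o's
formula and the identity $|G|^2=2F\cdot\xi$, we have $dU=F_1\,dt+U_k\,dW^k_t$, where
$$
F_1=\chi h(n\varphi)\frac{F\cdot\xi}{|\xi|^2}\,\xi+O(n^{-2}),\qquad
U_k=n^{-1}\chi h_1(n\varphi)G^k\frac{\xi}{|\xi|^2}.
$$
The vector field
$$
F_2^i=D_j\Big(n^{-1}\chi h_1(n\varphi)\frac{F^i\xi^j-F^j\xi^i}{|\xi|^2}\Big)
=\chi h(n\varphi)\Big(F^i-\frac{F\cdot\xi}{|\xi|^2}\,\xi^i\Big)+O(1/n)
$$
has zero divergence. Hence $(Dv,\,F_1+F_2,\,(\dv U_k)_k)$ lies in $\cE(\Gamma)$, and it
equals $\chi h(n\varphi)B+O(1/n)$. All the errors are uniform and vanish outside a fixed
bounded set, so they tend to zero in $\bL_2$. \qed

\begin{lemma}\label{l:stair}
For $\bar Y\in\bR^d$, $R>1$ and $\eps>0$ there is a laminate $\pi$ starting from
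$[0,\bar Y]$ such that
$$
\int\dist(\zeta,\cC)^2\,\pi(d\zeta)<\eps,\qquad
\int\big(2|Y|\wedge R|\bar Y|\big)^p\,\pi(d\zeta)\geq|\bar Y|^p\log R .
$$
\end{lemma}

\pf The case $\bar Y=0$ is trivial. By homogeneity we may assume that $\bar Y=e$ is a unit
vector. Put $\bar\zeta=[0,e]$.

{\bf Step 1}. We find $X_1,\dots,X_4$ and $\lambda_1,\dots,\lambda_4\geq0$ such that
\begin{equation}\label{e:contact}
[X_j,e]\in\cC,\qquad|X_j|=\kappa,\qquad\sum_j\lambda_j=1,\qquad\sum_j\lambda_jX_j=0 .
\end{equation}
The quotient in \eqref{e:kK} is the positive function
$\theta(4F\cdot\xi-2|G|^2)/|F+\theta\xi|^2$ on the compact set $\cC\cap\{|\xi|=1\}$. At
$\theta=1$ it equals $1-|X|^2/|Y|^2$, so its minimizers satisfy $|X|=\kappa|Y|$. Its
logarithmic derivative in $\theta$ at $\theta=1$ is $X'\cdot Y/|Y|^2$. If this derivative
had the same strict sign at all minimizers, a small change of $\theta$ would increase the
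minimum, which is impossible. So there is a minimizer with $X'\cdot Y\geq0$ and one with
$X'\cdot Y\leq0$.

The cone $\cC$ is invariant under multiplication by real numbers and, by isotropy, under
$(\xi,F,G)\mapsto(O\xi,OF,G)$ for orthogonal $O$. Hence it is also invariant under
$(\xi,F,G)\mapsto(O\xi,OF,-G)$. Rotate and rescale the two minimizers so that $Y=e$, and
adjoin their images under the last map with $O=2e\otimes e-I$. The midpoint of each point
and its image has $X=((X'\cdot e)e,0)$. One of the two numbers $X'\cdot e$ is nonnegative
and the other is nonpositive, so \eqref{e:contact} follows.

{\bf Step 2}. The vectors $B_j=[-X_j/\kappa,e]$ are null. Since $1/\kappa=p-1$,
$$
\sum_j\lambda_jB_j=\bar\zeta,\qquad\bar\zeta-B_j/p=(1-1/p)[X_j,e]\in\cC .
$$
Fix $\tau>0$ and start at $\zeta=\bar\zeta$. For each $j$ with $\lambda_j>0$ in turn,
split the current point $\zeta$ into $\zeta+\tau\lambda_jB_j$ and $\zeta-B_j/p$. The first
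point has relative weight $(1+p\tau\lambda_j)^{-1}$ and becomes the current point. The
second is left alone. It lies within $\sqrt2\,\tau$ of $\cC$ and has $|Y|\geq1/2$. At the
end of this round the current point is $(1+\tau)\bar\zeta$, with weight
$$
q_\tau=\prod_j(1+p\tau\lambda_j)^{-1}=1-p\tau+O(\tau^2).
$$
Fix $R'>R$ and perform $\lceil\tau^{-1}\log R'\rceil$ such rounds, dilating each by the
factor $1+\tau$ relative to the one before. Call the resulting laminate $\pi^\tau$.

As $\tau\to0$, the final current point tends to $R'\bar\zeta$ and its weight tends to
$(R')^{-p}$. All other points lie within $O(\tau R')$ of $\cC$. Since $0\in\cC$,
$$
\limsup_{\tau\to0}\int\dist(\zeta,\cC)^2\,\pi^\tau(d\zeta)\leq(R')^{2-p}.
$$
The points descending from $(1+\tau)^i\bar\zeta$ have total weight $q_\tau^i$ and satisfy
$2|Y|\geq(1+\tau)^i$. Hence $\liminf_{\tau\to0}\pi^\tau\{2|Y|\geq r\}\geq r^{-p}$ for
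$1\leq r\leq R$. By Fatou's lemma,
$$
\liminf_{\tau\to0}\int(2|Y|\wedge R)^p\,\pi^\tau(d\zeta)\geq\int_1^Rpr^{p-1}r^{-p}\,dr=p\log R .
$$
As $p>2$, it is enough to take $R'$ large and then $\tau$ small. \qed

\noindent{\bf Proof of Theorem \ref{t:sharp}.}
Let $u^0=e^{t\Delta}u_0$, with field $\Phi^0=(Du^0,Du^0,0)=[0,2Du^0]$. Put $t_n=2^{-n}T$
and $\Gamma_n=(t_n,t_{n-1}]$ for $n\geq1$. We write $\|\cdot\|_{p,n}$ for the norm of
$L^p(\Gamma_n\times\bR^d)$ at a fixed $\omega$. Truncated $L^p$-norms are stable under
perturbations in $L^2$:
\begin{equation}\label{e:trunc}
\big\|\,|Y_1|\wedge R-|Y_2|\wedge R\,\big\|_{p,n}^p\leq R^{p-2}\|Y_1-Y_2\|_{2,n}^2 .
\end{equation}

{\bf Step 1}. We claim that for each $n$ there is a number $R_n$ with the following
property. For every $\eps>0$ there is $\Phi_n=[X_n,Y_n]\in\bL_2$ which vanishes for
$t\notin\Gamma_n$, takes finitely many values, all in $\cC$, and satisfies
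\begin{equation}\label{e:block}
\dist_{\bL_2}\big(\Phi_n-1_{\Gamma_n}\Phi^0,\ \cE(\Gamma_n)\big)<\eps,\qquad
P\big(\|\,|Y_n|\wedge R_n\|_{p,n}<n\big)<2^{-n}.
\end{equation}

Put $C_0=\sup|2Du^0|$ and $\gamma_n=\|2Du^0\|_{p,n}^p>0$. Choose $R$ with
$\frac12\gamma_n\log R>(2n+2)^p$, and let $R_n=RC_0/2$. Approximate $2Du^0$ in
$L^2(\Gamma_n\times\bR^d)$ by a finite sum $\bar Y=\sum_i\bar Y_i1_{Q_i}$ over disjoint
bounded sets, with $|\bar Y|\leq C_0$ and $\|\bar Y\|_{p,n}^p\geq\gamma_n/2$. For each $i$
take a laminate $\pi^i$ from Lemma \ref{l:stair}, starting from $[0,\bar Y_i]$. Then
$$
\sum_i|Q_i|\int(|Y|\wedge R_n)^p\,\pi^i(d\zeta)>(n+1)^p,
$$
and $\sum_i|Q_i|\int\dist(\zeta,\cC)^2\pi^i(d\zeta)$ is as small as we wish. Realize each
$\pi^i$ on $Q_i$ by Lemma \ref{l:real}, and extend by zero. This gives a predictable
function $\Phi=[X,Y]$ with finitely many values. If the successive approximations are
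accurate enough, then the quantities
$$
\dist_{\bL_2}\big(\Phi-1_{\Gamma_n}\Phi^0,\cE(\Gamma_n)\big),\qquad
\|\dist(\Phi,\cC)\|_{\bL_2},\qquad P\big(\|\,|Y|\wedge R_n\|_{p,n}<n+1\big)
$$
are arbitrarily small. Let $\Phi_n$ be obtained by moving each value of $\Phi$ to a
nearest point of $\cC$. In view of \eqref{e:trunc}, it satisfies \eqref{e:block}.

{\bf Step 2}. The numbers $R_n$ do not depend on $\eps$. So we can choose $\eps_n>0$ with
$$
\sum_{j\geq n}\eps_j^2\leq2^{-n}R_n^{2-p}\qquad\hbox{for all }n .
$$
Take $\Phi_n$ from Step 1 with $\eps=\eps_n$, and take $v_n$ with a field
$\Psi_n\in\cE(\Gamma_n)$ such that
\begin{equation}\label{e:close}
\|1_{\Gamma_n}\Phi^0+\Psi_n-\Phi_n\|_{\bL_2}<\eps_n .
\end{equation}
For each of the finitely many values of $\Phi_n$, choose a pair $(a,\sigma)\in\cK$ that
represents it as $(\xi,a\xi,\sigma^*\xi)$. Use this pair at the points of
$\Omega\times\Gamma_n\times\bR^d$ where $\Phi_n$ has that value. This defines predictable
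$\cK$-valued coefficients for $0<t\leq T$. Let $u\in\bH^1_2$ be the solution of
\eqref{e:hom}. By It\^o's formula \cite{GK} and the Burkholder--Davis--Gundy inequality,
it has a version in $L^2(\Omega;C([0,T];L^2))$.

On $\Gamma_n$ the process $y=u-u^0-v_n$ satisfies
$$
dy=\dv(aDy+f_n)\,dt+(\sigma^*Dy+g_n)\cdot dW_t ,
$$
where $\|f_n\|_{\bL_2}+\|g_n\|_{\bL_2}\leq N\eps_n$ by \eqref{e:close}. Put
$e_n=\E\|u(t_n)-u^0(t_n)\|_{L^2}^2$. Since $v_n$ vanishes at both ends of $\Gamma_n$,
It\^o's formula and parabolicity give
$$
e_{n-1}+\delta\,\E\|Dy\|_{2,n}^2\leq e_n+N\eps_n^2 ,
$$
with $\delta>0$ and $N$ depending only on $\cK$. Since $e_j\to0$ as $j\to\infty$, it
follows that $e_n\leq N\sum_{j>n}\eps_j^2$, and then that
$\E\|Dy\|_{2,n}^2\leq N\sum_{j\geq n}\eps_j^2$. Together with \eqref{e:close}, this gives
$$
\E\|(a+I)Du-Y_n\|_{2,n}^2\leq N2^{-n}R_n^{2-p}.
$$
By \eqref{e:trunc}, \eqref{e:block} and Chebyshev's inequality,
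$$
P\big(\|(a+I)Du\|_{p,n}<n-1\big)\leq N2^{-n}.
$$
By the Borel--Cantelli lemma, $\|Du\|_{p,n}\to\infty$ almost surely, which completes the
proof. \qed

\noindent{\bf Proof of Corollary \ref{c:iff}.}
If $(p-1)\kappa(\cK)<1$, we apply Theorem \ref{t:L}(i) with the noise $W$ alone. Otherwise
take the coefficients of Theorem \ref{t:sharp}. By Remark \ref{r:cons}, a solution in
$\bH^1_p$ would coincide with the solution in $\bH^1_2$. Its gradient would then lie in
$\bL_2\cap\bL_p\subset\bL_{1+1/\kappa(\cK)}$, which is false. The equivalence with
\eqref{e:ppar} follows from \eqref{e:kK} and the identity
$1-(p-1)^{-2}=p(p-2)/(p-1)^2$. \qed

\noindent{\bf Proof of Theorem \ref{t:const}.}
The inequality is Theorem \ref{t:S}(ii) with $\lambda=0$, $X'=0$ and
$X''=\sqrt2\,(g-\wt g)$. Suppose that, for a single Wiener process $Z^1$, it holds with a
constant $C<(p-1)/\sqrt2$. Put $s=\sqrt2/(p-1)$ and
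$\cK=\{(I,\sigma):\sigma\in\bR^d,\ |\sigma|\leq s\}$. By Remark \ref{r:ex}(i),
$1+1/\kappa(\cK)=p$. Let $\sigma$ and $u$ be given by Theorem \ref{t:sharp}. Then $Du$ is a
fixed point in $\bL_2$ of the map
$$
\xi\mapsto De^{t\Delta}u_0+DJ_1(\sigma\cdot\xi).
$$
Since $s/\sqrt2<1$ and $Cs<1$, this map is a contraction both on $\bL_2$ and on
$\bL_2\cap\bL_p$. Hence $Du\in\bL_p$, which contradicts Theorem \ref{t:sharp}. \qed

\begin{thebibliography}{99}
\small

\bibitem{A} A. Agazzi, K. Astala, R. Ba\~nuelos et al., Sharp higher integrability
theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform, arXiv:2609.28311.

\bibitem{As} K. Astala, Area distortion of quasiconformal mappings, {\em Acta Math.}
{\bf 173} (1994), 37--60.

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., Convex integration and the
$L^p$ theory of elliptic equations, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}
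{\bf 7} (2008), 1--50.

\bibitem{BM} A. Baernstein II and S. J. Montgomery-Smith, Some conjectures about integral
means of $\partial f$ and $\bar\partial f$, in {\em Complex Analysis and Differential
Equations (Uppsala, 1997)}, Uppsala Univ., 1999, 92--109.

\bibitem{BeV} S. Bechtel and M. Veraar, An extrapolation result in the variational
setting: improved regularity, compactness, and applications to quasilinear systems,
arXiv:2311.01271.

\bibitem{BrV} Z. Brze\'zniak and M. Veraar, Is the stochastic parabolicity condition
dependent on $p$ and $q$?, {\em Electron. J. Probab.} {\bf 17} (2012), no. 56.

\bibitem{Bu} D. L. Burkholder, Sharp inequalities for martingales and stochastic
integrals, {\em Ast\'erisque} {\bf 157--158} (1988), 75--94.

\bibitem{CK1} Z.-Q. Chen and K.-H. Kim, An $L_2$-theory for a class of SPDEs driven by
L\'evy processes, {\em Sci. China Math.} {\bf 55} (2012), 2233--2246.

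\bibitem{CK2} Z.-Q. Chen and K.-H. Kim, An $L^p$-theory of non-divergence form SPDEs
driven by L\'evy processes, arXiv:1007.3295.

\bibitem{DL} H. Dong and Z. Li, On one-space dimensional parabolic equations with
measurable coefficients: Sobolev estimates and the Alexandrov maximum principle,
arXiv:2609.25568.

\bibitem{F} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic
equations, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 20} (2003), 889--909.

\bibitem{G} A. Guerra, Quasiconvexity of the Burkholder function on symmetric matrices,
arXiv:2608.23388.

\bibitem{GK} I. Gy\"ongy and N. V. Krylov, On stochastic equations with respect to
semimartingales II. It\^o formula in Banach spaces, {\em Stochastics} {\bf 6} (1982),
153--173.

\bibitem{IS} T. Iwaniec and C. Sbordone, Quasiharmonic fields, {\em Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire} {\bf 18} (2001), 519--572.

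\bibitem{KK} K.-H. Kim and P. Kim, An $L_p$-theory of a class of stochastic equations with
the random fractional Laplacian driven by L\'evy processes, {\em Stochastic Process.
Appl.} {\bf 122} (2012), 3921--3952.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia, {\em An Introduction to Variational
Inequalities and Their Applications}, Academic Press, 1980.

\bibitem{Kr99} N. V. Krylov, An analytic approach to SPDEs, in {\em Stochastic Partial
Differential Equations: Six Perspectives}, Math. Surveys Monogr. {\bf 64}, Amer. Math.
Soc., 1999, 185--242.

\bibitem{Kr09} N. V. Krylov, On divergence form SPDEs with VMO coefficients, {\em SIAM J.
Math. Anal.} {\bf 40} (2009), 2262--2285.

\bibitem{Ku} H. Kunita, Stochastic differential equations based on L\'evy processes and
stochastic flows of diffeomorphisms, in {\em Real and Stochastic Analysis},
Birkh\"auser, 2004, 305--373.

\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order
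elliptic divergence equations, {\em Ann. Scuola Norm. Sup. Pisa (3)} {\bf 17} (1963),
189--206.

\bibitem{MP} R. Mikulevi\v cius and H. Pragarauskas, On $L_p$-estimates of some singular
integrals related to jump processes, {\em SIAM J. Math. Anal.} {\bf 44} (2012),
2305--2328.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type
$(1,1)$ bound for the vector Riesz transform on $\bR^n$, arXiv:2608.18068.

\bibitem{Pr} P. E. Protter, {\em Stochastic Integration and Differential Equations},
2nd ed., Springer, 2004.

\bibitem{St} E. M. Stein, {\em Singular Integrals and Differentiability Properties of
Functions}, Princeton Univ. Press, 1970.

\bibitem{T} H. Triebel, {\em Interpolation Theory, Function Spaces, Differential
Operators}, North-Holland, 1978.

\end{thebibliography}

\end{document}
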